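\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newcommand{\col}{\mathrm{col}}
\newcommand{\Tag}{\mathrm{Tag}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\dig}[1]{\langle #1\rangle}

\title{Stable Addresses: Linear-Time Codes for Mixed Synchronization Errors\\ beyond the Gilbert--Varshamov Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a fixed number $t$ of insertions, deletions, substitutions, and adjacent transpositions, the Gilbert--Varshamov (GV) argument gives codes with redundancy $2t\log n+O(1)$, and En~Gad recently lowered the existential coefficient to $2t-1$. Explicit codes with coefficient $2t$ have just been found, but for general $t$ they all enumerate $n^{\Theta(t)}$ error patterns. Bui, Hagiwara, Vu, and Wang asked whether the GV coefficient can be reached in time $f(t)\cdot n^{O(1)}$.

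We show that \emph{linear} time suffices, even for a smaller coefficient. For every fixed $t$ and $\eps>0$, and over every fixed alphabet, we construct codes that correct $t$ such errors, or any $t$ bounded substring edits, with redundancy $(2t-1+\eps)\log n$. Construction, encoding, and decoding are deterministic and take $O(n)$ time. A variant is list decodable in linear time, with constant list size and redundancy $(t+\eps)\log n$, which approaches the sphere-packing bound.

The main tool is a family of \emph{stable addresses}: constantly many ways of naming the short blocks of a string by their approximate positions, almost all of which are left exactly unchanged by any $t$ edits. With these addresses, the error patterns of all messages lie in finitely many fixed algebraic families. One generic system of polynomial checks of constant size then replaces the search over error patterns.
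\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

An insertion or a deletion changes the position of every symbol that follows it. Checks that refer to fixed positions are therefore of little use against synchronization errors, and the algebraic codes that handle substitutions so well have had no counterpart here. We study the regime introduced by Levenshtein~\cite{Lev66}, in which the number $t$ of errors is fixed and the block length $n$ grows. We are interested in the redundancy of a code and in the time needed to use it.

Let $\Sigma$ be an alphabet of fixed size $q\ge2$. A \emph{$b$-substring edit} replaces a substring of length at most $b$ by a string of length at most $b$, where either may be empty. For $b=1$ these are the usual edits: insertions, deletions, and substitutions. The case $b=2$ includes adjacent transpositions, and hence all Damerau--Levenshtein (DL) errors. The redundancy of $\mathcal C\subseteq\Sigma^n$ is $n\log q-\log|\mathcal C|$ bits. For $t$ errors, sphere packing forces redundancy $t\log n-O(1)$, and the greedy Gilbert--Varshamov (GV) argument attains $2t\log n+O(1)$~\cite{Lev66,Lev02}. For $t\ge2$, En~Gad~\cite{EnGad26} proved that codes with redundancy $(2t-1)\log n+O(\log\log n)$ exist.

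Three recent papers reach the GV coefficient $2t$ explicitly: Bui, Hagiwara, Vu, and Wang~\cite{BHVW26} by seed recycling, Xie and Chen~\cite{XC26} by multicoloring, and Gabrys, Singhvi, and Yaakobi~\cite{GSY26} by conditional expectations. Each of them certifies a hash function by running through all patterns of $2t$ errors, which takes at least $n^{2t}$ steps. The authors of~\cite{BHVW26} pose as a major challenge the construction of such codes with running time $f(t)\cdot n^{O(1)}$. They also ask, as do Xie and Chen, for explicit codes with En~Gad's coefficient.

\subsection{Our results}

We answer the first question, with exponent one. The same codes come within an arbitrarily small $\eps$ of En~Gad's coefficient.

\begin{theorem}[Main theorem]\label{thm:main}
Fix integers $q\ge2$ and $b,t\ge1$ and a rational $\eps>0$. For all sufficiently large $n$ there is a code $\mathcal C\subseteq\Sigma^n$ that corrects any $t$ $b$-substring edits and has redundancy at most
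\[
(2t-1+\eps)\log n .
\]
The code has a deterministic encoder and a deterministic decoder that run in time $O(n)$, including all precomputation.
\end{theorem}

The algorithms are uniform. Given $q,b,t,\eps$, they run in time $f(q,b,t,\eps)\cdot n$ for a computable function $f$ and use no advice. If a bounded list of answers is acceptable, the same method gives nearly optimal redundancy.

\begin{theorem}[List decoding]\label{thm:list}
With $q,b,t,\eps$ fixed as above, for all sufficiently large $n$ there is a code $\mathcal C\subseteq\Sigma^n$ with redundancy at most $(t+\eps)\log n$ that is list decodable from any $t$ $b$-substring edits with list size $O(1)$. Encoding and list decoding are deterministic and take time $O(n)$, including all precomputation.
\end{theorem}

The coefficient $t$ cannot be lowered here, since a constant list size changes the sphere-packing bound only by an additive constant. Both theorems hold for every message and every error pattern.

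\begin{table}[t]
\centering\small
\caption{Codes correcting a fixed number $t\ge2$ of errors. The last column gives the decoding time.}
\label{tab:comparison}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
\toprule
\textbf{Reference} & \textbf{Errors} & \textbf{Redundancy} & \textbf{Time}\\
\midrule
\cite{BGZ18} & deletions & $O(t^2\log t\,\log n)$ & $O(n\log^4n)$\\
\cite{CJLW18} & edits & $O(t\log n)$ & $\mathrm{poly}(n)$\\
\cite{LGF25} & edits & $4t\log n+O(\log\log n)$ & $n^{\Theta(t)}$\\
\cite{BHVW26} & DL errors & $2t\log n+O(\log\log n)$ & $O(n^{2t+2}\log^2n)$\\
\cite{XC26} & edits & $2t\log n+O(\log\log n)$ & $\widetilde O(n^{7t+2})$\\
\cite{GSY26} & edits & $2t\log n+O(1)$ & $n^{\Theta(t)}$\\
\cite{EnGad26} & substring edits & $(2t-1)\log n+O(\log\log n)$ & existence only\\
\midrule
\textbf{Theorem~\ref{thm:main}} & substring edits & $\boldsymbol{(2t-1+\eps)\log n}$ & $\boldsymbol{O(n)}$\\
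\bottomrule
\end{tabular}
\end{table}

Table~\ref{tab:comparison} places Theorem~\ref{thm:main} among earlier results, which fall into two groups. The codes of Brakensiek, Guruswami, and Zbarsky~\cite{BGZ18} and of Cheng, Jin, Li, and Wu~\cite{CJLW18} have running times of fixed degree, but their coefficients are far from $2t$. The smaller coefficients $8t$~\cite{SB21}, $4t$~\cite{SGB20,LGF25}, and $2t$~\cite{BHVW26,XC26,GSY26} were all obtained by searching a ball of radius $\Theta(t)$. For two deletions, Guruswami and H\aa stad~\cite{GH21} reached the GV coefficient with explicit checks, and obtained list size two with redundancy $(3+o(1))\log n$. Further results on list decoding a fixed number of deletions appear in~\cite{LGF25,Lin26}.

We do not improve En~Gad's existential coefficient. The function $f$ is also very large, so our results concern the dependence on $n$ and do not yield practical codes.

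\subsection{Technique overview}

The construction has three components.
\begin{enumerate}[leftmargin=*]
\item \emph{Stable addresses (Section~\ref{sec:addresses}).} We cut the string into short blocks at the occurrences of a marker. As in~\cite{BGZ18}, we use every pattern of a constant length as a marker, so that any $2t$ edits leave most markers intact. For an intact marker, the edits do not change the block numbers. However, block numbers for different markers are unrelated. Positions are common to all markers, but the edits shift them.

We obtain both properties by writing the position of a block as a sum over a tree of constant depth and rounding each summand. An edit affects only constantly many summands, and for most choices of the rounding threshold it affects none of the rounded ones. A marker together with a threshold is a \emph{view}. Most views keep every address fixed, and all views agree on where an edit took place, up to $O(1)$ cells. Trees for prefix sums~\cite{Fen94} and shifted rounding~\cite{HM85,SZ99} are standard tools. The point here is that their combination gives both properties at once.

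\item \emph{Generic checks (Section~\ref{sec:checks}).} A complete tag for each view would be far too long. Instead, each view contributes a small share of the checks, and we discard the shares of the damaged views. Because the views agree on locations, the remaining checks are polynomials in one unknown location per error, and in auxiliary unknowns of small total dimension. A dimension count shows that generic polynomials do as well as a random hash. This is the random algebraic method of Bukh~\cite{Buk15}, including its use of many simultaneous solutions to bound the number of solutions~\cite{Buk15,BC18}. The polynomial system does not depend on $n$ or on the message. It is found once, and quantifier elimination turns it into a fast procedure for locating errors.

\item \emph{Saving one more $\log n$ (Section~\ref{sec:tags}).} With $(2t-1+\eps)\log n$ bits of checks, some patterns of $2t$ separated errors remain undetected. Each cell shares such a pattern with only $O(1)$ other cells. A coloring of the cells then lets $O(\log\log n)$ further bits detect these patterns. The idea of allowing a sparse set of conflicts and coloring them afterwards is due, in this setting, to En~Gad~\cite{EnGad26}; see also~\cite{LGF25}. Those papers color words, whereas we color fewer than $n$ cells.
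\end{enumerate}

\subsection{Outline and notation}

Sections~\ref{sec:addresses} and~\ref{sec:checks} develop the two tools independently. Section~\ref{sec:tags} combines them into a tag, and Section~\ref{sec:codes} proves Theorems~\ref{thm:main} and~\ref{thm:list}. Open problems follow in Section~\ref{sec:discussion}. Three elementary lemmas are proved in Appendix~\ref{app:elementary}.

Logarithms are to base $2$. Constants, including those in $O(\cdot)$, may depend on $q,b,t,\eps$, and $n$ is sufficiently large. Time is measured on a RAM with $O(\log n)$-bit words. We write $[k]=\{1,\dots,k\}$ and fix
\[
b_1=2tb,\qquad \lambda=4tb_1,\qquad C=16t .
\]

\section{Stable addresses}\label{sec:addresses}

This section has three constant parameters: a marker length $\ell$, a tree depth $M\ge2$, and a number $R$ of rounding thresholds. Their values are chosen in Section~\ref{sec:tags}.

\subsection{Alignments}

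Let $d_b(x,x')$ be the least number of $b$-substring edits that turn $x$ into $x'$. Edits are reversible, so $d_b$ is a metric. A \emph{$(k,L)$-alignment} of $x$ and $x'$ is a pair of factorizations
\[
x=u_0\,\alpha_1u_1\cdots\alpha_su_s,\qquad x'=u_0\,\alpha'_1u_1\cdots\alpha'_su_s,
\]
with $s\le k$ and $|\alpha_i|,|\alpha_i'|\le L$. Any factor may be empty. The $u_i$ are the \emph{common parts} and the pairs $(\alpha_i,\alpha_i')$ are the \emph{sites}. The \emph{position} of a site is the number of symbols of $x$ before $\alpha_i$. Such an alignment shows that $d_L(x,x')\le k$. The next lemma is a converse.

\begin{lemma}[Alignments]\label{lem:align}
Suppose that $d_L(x,x')\le k$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item There is an alignment with at most $k$ sites in which $\sum_i|\alpha_i|\le kL$ and $\sum_i|\alpha_i'|\le kL$.
\item If the same number of symbols is removed from the ends of both strings, or from the beginnings of both, then the remaining strings have a $(k,2kL)$-alignment.
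\end{enumerate}
\end{lemma}

\subsection{Markers, blocks, and colors}

A \emph{marker} is any of the $J=q^\ell$ strings of length $\ell$. A string is \emph{$g$-rich} if each of its substrings of length $g$ contains every marker. Richness costs one symbol, by the sequence replacement technique~\cite{WI10}.

\begin{lemma}[Rich encoding]\label{lem:rich}
There is $G_0=O(\log n)$ such that, for every $1\le k\le n$, there is an injection from $\Sigma^{k-1}$ into the $G_0$-rich strings of length $k$. The injection and its inverse are computable in time $O(n)$.
\end{lemma}

If $x$ is $g$-rich and has a $(t,b_1)$-alignment with $y$, then $y$ is $((t+1)g+tb_1)$-rich. Indeed, every substring of $y$ of that length contains $g$ consecutive symbols of one common part. Put
\[
G_1=(t+1)G_0+tb_1,\qquad G=(t+1)G_1+tb_1=O(\log n).
\]
We call a string \emph{admissible} if it is $G$-rich and has length at most $2n$.

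Fix a marker $\pi$, and cut an admissible string $x$ immediately before the first symbol of each occurrence of $\pi$. This writes $x=X_0X_1X_2\cdots$ as a concatenation of at most $2n+1$ \emph{blocks}. Each block has length at most $G$, and only $X_0$ can be empty. Let $P(i)=|X_0\cdots X_{i-1}|$ be the position of block $i$. We summarize the content of a block by a short color.

\begin{lemma}[Colors]\label{lem:color}
For every constant $\gamma$ there is a map $\col$, from strings of length at most $\gamma\log n$ to bit strings of a common length $O(\log\log n)$, such that
\[
u\ne u'\ \text{ and }\ d_\lambda(u,u')\le2t\quad\Longrightarrow\quad\col(u)\ne\col(u').
\]
After $o(n)$ precomputation, $\col(u)$ is computable in time $O(|u|+1)$.
\end{lemma}

We take $\gamma$ so that $\gamma\log n\ge\max\{G,(2t+\eps)\log n\}$.

\subsection{Rounding the positions}

Let $w$ be the least integer with $w^M>2n$, and put
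\[
\Delta=2t\lambda+1,\qquad S=R\Delta,\qquad D=MwS+G=\Theta(n^{1/M}).
\]
A \emph{node} is an interval of block numbers of the form $[aw^h,(a+1)w^h)$ with $0\le h<M$. Every block lies in $M$ nodes. The \emph{length} $g(I)$ of a node $I$ is the total length of the blocks in it. The base-$w$ expansion of $i$ partitions $[0,i)$ into a set $\mathcal I(i)$ of fewer than $Mw$ nodes, so $P(i)=\sum_{I\in\mathcal I(i)}g(I)$.

A \emph{view} is a pair $v=(\pi,r)$, where $\pi$ is a marker and $0\le r<R$. There are $JR$ views. In view $v$ we use the blocks of $\pi$ and define the \emph{rounded length} of a node and the \emph{cell} of a block by
\[
g_r(I)=S\left\lfloor\frac{g(I)+r\Delta}{S}\right\rfloor,\qquad
c_v(i)=\left\lfloor\frac1D\sum_{I\in\mathcal I(i)}g_r(I)\right\rfloor .
\]
The \emph{address} of block $i$ is the pair $(c_v(i),\ i\bmod 5D)$. Its second entry, the \emph{counter}, depends on $\pi$ but not on $r$.

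All addresses can be computed in time $O(n)$. If $w^h$ is the largest power of $w$ dividing $i\ge1$, then $\mathcal I(i)$ consists of $\mathcal I(i-w^h)$ and one more node.

\begin{example}
For a small illustration take $\Delta=2$ and $R=3$, so that $S=6$. Suppose an insertion changes three node lengths from $(7,11,4)$ to $(7,12,4)$. For $r=0$ the rounded lengths change from $(6,6,0)$ to $(6,12,0)$. For $r=1$ and $r=2$ they equal $(6,12,6)$ both before and after the insertion.
\end{example}

\subsection{Most views are good}

Consider admissible strings $x,x'$ with a $(2t,\lambda)$-alignment. A marker is \emph{intact} if each of its occurrences, in either string, lies inside a single common part. For an intact marker the two strings are cut at the same places of the common parts. They therefore have equally many blocks, each site lies in one block, and corresponding blocks $X_i,X_i'$ are aligned by the sites they contain. In particular, $X_i=X_i'$ if block $i$ contains no site, and $d_\lambda(X_i,X_i')\le2t$ always.

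A view $(\pi,r)$ is \emph{good} if $\pi$ is intact and every node has the same rounded length $g_r$ in the two strings.

\begin{theorem}[Stable addresses]\label{thm:address}
Let $x,x'$ be admissible strings with a $(2t,\lambda)$-alignment.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item In every view, distinct blocks of $x$ have distinct addresses.
\item The fraction of views that are not good is at most $4t(\lambda+\ell)/J+2tM/R$.
\item In a good view $v$, corresponding blocks of $x$ and $x'$ have the same address. If block $i$ contains a site at position $z$, then $|c_v(i)-z/D|\le2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $|g_r(I)-g(I)|<S$, the sum defining $c_v(i)$ is within $MwS$ of $P(i)$. As $D=MwS+G$, it follows that
\begin{equation}\label{eq:cell}
|c_v(i)-z/D|\le2\qquad\text{whenever }|z-P(i)|\le G .
\end{equation}
Two blocks in the same cell thus have positions at most $4D$ apart. Their numbers differ by at most $4D+1<5D$, so their counters differ. This proves (a). Part (c) follows from the definition of a good view and from~\eqref{eq:cell}.

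For (b), consider a substring of length $\ell$ that is not inside one common part. It either overlaps a site or straddles an empty one. Each site accounts for at most $\lambda+\ell$ such substrings in each string, so at most $4t(\lambda+\ell)$ markers are not intact.

Now fix an intact marker. At most $2tM$ nodes contain a site, and only these can change length. Suppose a node has lengths $g\le g'$ in the two strings, so that $g'-g\le2t\lambda<\Delta$. Its rounded lengths differ only if $(g,g']$ contains an integer congruent to $-r\Delta$ modulo $S$. That integer is a multiple of $\Delta$. The interval contains at most one such multiple, and this multiple determines $r$. Hence each node rules out at most one value of $r$.
\end{proof}

\section{Generic checks}\label{sec:checks}

This section is purely algebraic and does not involve $n$. Fix positive integers $m,\mu,e$ and $s_0<2t$, and a rational $0<\eta<1$, such that
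\begin{equation}\label{eq:budget}
(1-\eta)JRe>s_0m+4tJ\mu .
\end{equation}
Each view $v$ will receive a polynomial map $T_v$ with $m+\mu$ inputs and $e$ outputs. The first $m$ inputs will hold a cell, and the other $\mu$ will hold a counter and a color.

\subsection{Shapes and realizations}

A shape records the bounded combinatorial information about an error pattern. A realization supplies the locations and the contents.

\begin{definition}\label{def:shape}
A \emph{shape} consists of the following.
\begin{itemize}[leftmargin=*]
\item A set $V$ of at least $(1-\eta)JR$ views, and an integer $s\in[2t]$, called the \emph{size}.
\item For each marker $\pi$ that occurs in $V$, an index set $I_\pi=[n_\pi]$ with $n_\pi\le4t$, signs $\theta_{\pi,i}\in\{\pm1\}$ for $i\in I_\pi$, and a surjection $o_\pi:I_\pi\to[s]$.
\item For each $v=(\pi,r)\in V$ and $i\in I_\pi$, an \emph{offset} $\delta_{v,i}\in\{-C,\dots,C\}^m$.
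\end{itemize}
A \emph{realization} of the shape over a field $\K$ consists of \emph{labels} $a_1,\dots,a_s\in\K^m$ and \emph{data} $\omega_{\pi,i}\in\K^\mu$ such that, in each view $v=(\pi,r)\in V$, the \emph{points}
\[
z_{v,i}=(a_{o_\pi(i)}+\delta_{v,i},\ \omega_{\pi,i}),\qquad i\in I_\pi,
\]
are distinct. Its \emph{value} is
\[
\Bigl(\sum_{i\in I_\pi}\theta_{\pi,i}T_v(z_{v,i})\Bigr)_{v=(\pi,r)\in V}\in\K^{e|V|}.
\]
A sequence of realizations of one shape is \emph{fresh} if every member has, in every view $v\in V$, a point that no earlier member has in that view.
\end{definition}

There are finitely many shapes. A realization of size $s$ has at most $sm+4tJ\mu$ coordinates, and this number does not depend on $R$.

\subsection{Choosing the polynomials}

We use the quantifier elimination theorem of Tarski and Chevalley in the following form (see~\cite[Section~3.2]{Mar02}). There is an algorithm that converts any first-order formula in the language of rings into a quantifier-free formula with integer coefficients that is equivalent to it over every algebraically closed field. A quantifier-free sentence only compares integers. Thus the truth of a sentence in characteristic $0$ is decidable, and a sentence that holds in characteristic $0$ holds in every characteristic above a computable bound.

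\begin{theorem}[Generic checks]\label{thm:generic}
Let $N=eJR+m+1$. One can compute polynomial maps $T_v$ with integer coefficients, and an integer $p_0$, such that the following hold over $\overline{\F}_p$ for every prime $p\ge p_0$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item No realization of size at most $s_0$ has value $0$.
\item For a shape of size at most $s_0$, no fresh sequence of $N$ realizations has a common value.
\item For a shape of size $s_0+1$, no fresh sequence of $N$ realizations has both a common value and a common first label $a_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first work over $\mathbb C$. Let $\mathcal P$ be the affine space of all tuples $T=(T_v)_v$ of polynomial maps of degree at most $4tN$. Fix a shape. By~\eqref{eq:budget},
\begin{equation}\label{eq:gap}
s_0m+4tJ\mu\le e|V|-1 .
\end{equation}

For (b) and (c), let $\mathcal X$ be the constructible set of tuples $(\rho_1,\dots,\rho_N,h)$ in which $\rho_1,\dots,\rho_N$ is a fresh sequence and $h\in\mathbb C^{e|V|}$. In case (c) we also require a common first label. In both cases,~\eqref{eq:gap} and the choice of $N$ give
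\[
\dim\mathcal X\le e|V|+m+N(s_0m+4tJ\mu)<Ne|V| .
\]

Fix an element of $\mathcal X$. The requirement that every $\rho_j$ have value $h$ is a system of $Ne|V|$ affine-linear equations in the coefficients of $T$. We claim that their linear parts are independent. Different views, and different outputs within a view, involve disjoint sets of coefficients, so it suffices to consider one output of one $T_v$. The $N$ realizations have at most $4tN$ points in view $v$, and a polynomial of degree at most $4tN$ can take arbitrary values on these points. By freshness, the $j$th equation involves, with coefficient $\pm1$, the value at a point that occurs in no earlier equation. The equations are therefore triangular, which proves the claim.

It follows that the set of pairs in $\mathcal X\times\mathcal P$ that satisfy the equations has dimension at most
\[
\dim\mathcal X+\dim\mathcal P-Ne|V|<\dim\mathcal P .
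\]
Its projection to $\mathcal P$, which is the set of $T$ that violate (b) or (c) for this shape, lies in a proper subvariety. For (a), argue in the same way with one realization and $h=0$. There are $e|V|$ independent equations, and by~\eqref{eq:gap} the realizations form a set of smaller dimension.

There are finitely many shapes, and integer points are Zariski dense in $\mathcal P$. Hence some integer $T$ satisfies (a)--(c) over $\mathbb C$. For a given integer $T$, these properties form a first-order sentence. We can therefore find such a $T$ by enumeration, and then compute $p_0$.
\end{proof}

\subsection{Listing the labels}

Fix these maps and a prime $p\ge p_0$. For a shape $\sigma$ of size at most $s_0$, let $\Lambda_\sigma(h)\subseteq\overline{\F}_p^{\,m}$ be the set of all labels of realizations with value $h$. For a shape $\sigma$ of size $s_0+1$, let $\Lambda'_\sigma(a)$ be the set of all labels of realizations with value $0$ and first label $a$.

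\begin{corollary}[Few labels]\label{cor:labels}
The sets $\Lambda_\sigma(h)$ and $\Lambda_\sigma'(a)$ have at most $B=2tN(4C+1)^m$ elements. Given $h$ or $a$ with coordinates in $\F_p$, their elements in $\F_p^m$ can be listed with $O(p)$ operations in $\F_p$.
\end{corollary}

\begin{proof}
Suppose that one of these sets has more than $B$ elements. We choose $N$ of the realizations that define it, one at a time. At each step, at most $B$ vectors differ from a label already used by an element of $\{-2C,\dots,2C\}^m$. Choose a realization with a label $a_k$ that is not among them. Since each $o_\pi$ is surjective, this realization has a point $(a_k+\delta,\omega)$ in every view of $V$, and that point is new. The sequence is fresh, contradicting Theorem~\ref{thm:generic}(b) or (c).

For $j\le m$, the statement ``some element of the set begins with $\xi_1,\dots,\xi_j$'' is a first-order formula in $\xi_1,\dots,\xi_j$ and in $h$ or $a$. It is equivalent to a fixed quantifier-free formula, which can be evaluated with $O(1)$ field operations. We build the elements one coordinate at a time, trying all $p$ extensions of each surviving prefix. At most $B$ prefixes survive at each length.
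\end{proof}

\section{From addresses to tags}\label{sec:tags}

\subsection{The tag}

Let $s_0=2t-1$ for Theorem~\ref{thm:main} and $s_0=t$ for Theorem~\ref{thm:list}. In both cases $t\le s_0<2t$. Choose the constants in the following order:
\begin{enumerate}[leftmargin=*]
\item $\eta\le1/2$ with $s_0/(1-\eta)\le s_0+\eps/4$;
\item $\ell$ with $4t(\lambda+\ell)/J\le\eta/4$, where $J=q^\ell$;
\item $M\ge2t$ with $16tJ/M\le\eps/4$;
\item $R$ with $2tM/R\le\eta/4$;
\item a multiple $m\ge2M$ of $M$ with $JR/m\le\eps/4$, and $\mu=2m/M$;
\item the least integer $e$ that satisfies~\eqref{eq:budget}.
\end{enumerate}
By Theorem~\ref{thm:address}(b), at most an $\eta/2$ fraction of the views fail to be good for any given $(2t,\lambda)$-alignment. Moreover,
\begin{equation}\label{eq:size}
JRe\le\frac{s_0m+8tJm/M}{1-\eta}+JR\le\Bigl(s_0+\frac{3\eps}4\Bigr)m .
\end{equation}

Let $p$ be the least prime with $p^m\ge n$, so that $p=\Theta(n^{1/m})$. Every cell is an integer between $0$ and $2n/D+1<p^m$. We write $\dig c\in\F_p^m$ for the vector of base-$p$ digits of a cell $c$. Adding an integer between $0$ and $C$ changes the lowest digit by that integer modulo $p$, and every other digit by a carry of $0$ or $1$ modulo $p$. Hence
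\begin{equation}\label{eq:digits}
|c-c'|\le C\quad\Longrightarrow\quad\dig c-\dig{c'}\in\{-C,\dots,C\}^m\pmod p .
\end{equation}
There are $n^{1/M+o(1)}$ pairs consisting of a counter and a color, and $p^\mu\ge n^{2/M}$. We may therefore encode the pair $(i\bmod5D,\ \col(X))$ injectively, through its digits, as a vector $\omega(i,X)\in\F_p^\mu$. For an admissible string $x$ and a view $v$, define
\[
F_v(x)=\sum_iT_v\bigl(\dig{c_v(i)},\ \omega(i,X_i)\bigr)\in\F_p^e .
\]
When $s_0=t$, we set $\Tag_v(x)=F_v(x)$.

When $s_0=2t-1$, we add a short second component. For a cell $c$, let $\Gamma(c)$ be the set of cells $c'\ne c$ such that $\dig{c'}\in\Lambda'_\sigma(\dig c)$ for some shape $\sigma$ of size $2t$. By Corollary~\ref{cor:labels}, $|\Gamma(c)|$ is at most a constant $B'$, and all these sets can be listed in time $O(pn/D)=o(n)$. Join each $c$ to the members of $\Gamma(c)$. Every subgraph of this graph has a vertex of degree at most $2B'$. So in time linear in the number of cells we can find a map $\chi$ from cells to $2B'+1$ \emph{classes} such that
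\begin{equation}\label{eq:class}
c'\in\Gamma(c)\quad\Longrightarrow\quad\chi(c')\ne\chi(c).
\end{equation}
For each class $\kappa$, let
\[
K_{v,\kappa}(x)=\bigoplus_{i:\ \chi(c_v(i))=\kappa}\col(X_i),
\]
where $\oplus$ is bitwise addition. Let $\Tag_v(x)$ consist of $F_v(x)$ and all the $K_{v,\kappa}(x)$.

In both cases, $\Tag(x)$ is the list of all $\Tag_v(x)$. It is computable in time $O(n)$, and by~\eqref{eq:size} its length in bits is at most
\begin{equation}\label{eq:taglength}
\Bigl(s_0+\frac{3\eps}4\Bigr)\log n+O(\log\log n).
\end{equation}

\subsection{Error patterns are realizations}

Group the sites of an alignment into \emph{clusters}, placing consecutive sites in the same cluster when the common part between them has length at most $5D$. The \emph{texts} of a cluster are the substrings of $x$ and of $x'$ that run from its first site through its last. The alignment is \emph{reduced} if the two texts of every cluster are different.

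A cluster with equal texts can be absorbed into the surrounding common parts. This leaves the other clusters unchanged. It also keeps every good view good, because intact markers stay intact, and because blocks and node lengths depend only on the strings. Thus every alignment can be reduced. We call block $i$ \emph{changed} if $X_i\ne X_i'$.

\begin{lemma}[Realizing a difference]\label{lem:realize}
Let $x\ne x'$ be admissible strings with a reduced $(2t,\lambda)$-alignment that has $s$ clusters. Let $V$ be a set of at least $(1-\eta)JR$ good views, and let $v_0\in V$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item In each view of $V$, every changed block belongs to exactly one cluster, and every cluster has a changed block.
\item For each cluster $k$, let $c_k$ be the cell of one of its changed blocks in view $v_0$. Then $c_1,\dots,c_s$ are distinct, and every site of cluster $k$ has position within $CD$ of $c_kD$.
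\item Some shape with view set $V$ and size $s$ has a realization over $\F_p$ with labels $\dig{c_1},\dots,\dig{c_s}$ and value $(F_v(x)-F_v(x'))_{v\in V}$. Its points in view $v$ are the arguments of $T_v$ at the changed blocks, with sign $+1$ for $x$ and sign $-1$ for $x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A common part between two clusters is longer than $5D\ge G$, so it contains every marker. Hence no block contains sites of two clusters. Every changed block contains a site, so it belongs to exactly one cluster, and there are at most $2t$ changed blocks.

Now fix a cluster with texts $A\ne A'$, and concatenate the blocks from the one containing its first site through the one containing its last. The result is $uAu'$ in $x$ and $uA'u'$ in $x'$, for the same strings $u$ and $u'$. One of these blocks is therefore changed, which proves (a).

The positions of two sites in the same cluster differ by at most $(2t-1)(5D+\lambda)\le12tD$. The positions of sites in different clusters differ by more than $5D$. Together with Theorem~\ref{thm:address}(c), this proves (b). It also shows that, in every view of $V$, every changed block of cluster $k$ has its cell within $12t+4\le C$ of $c_k$.

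For (c), fix a marker $\pi$ that occurs in $V$. Give each changed block $i$ two indices in $I_\pi$, one with sign $+1$ and data $\omega(i,X_i)$, and one with sign $-1$ and data $\omega(i,X_i')$. These data do not depend on $r$. Let $o_\pi$ send both indices to the cluster $k$ of the block; by (a), $o_\pi$ is surjective. In view $v=(\pi,r)$, give both indices an offset that represents $\dig{c_v(i)}-\dig{c_k}$, as~\eqref{eq:digits} allows. The resulting points are the ones in the statement.

These points are distinct. Different blocks have different addresses by Theorem~\ref{thm:address}(a), and the two versions of a changed block have different colors by Lemma~\ref{lem:color}. Finally, an unchanged block has the same address and color in both strings, so it cancels in $F_v(x)-F_v(x')$.
\end{proof}

\begin{theorem}[Separation]\label{thm:separation}
Let $s_0=2t-1$, and let $x\ne x'$ be admissible strings with a $(2t,\lambda)$-alignment. Then $\Tag_v(x)\ne\Tag_v(x')$ for more than an $\eta/2$ fraction of the views.
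\end{theorem}

\begin{proof}
Suppose otherwise. Reduce the alignment, and let $V$ be the set of good views in which the tags agree. Then $|V|\ge(1-\eta)JR$, and Lemma~\ref{lem:realize} gives a realization with value $0$. By Theorem~\ref{thm:generic}(a), its size is $2t$.

Each cluster is therefore a single site. So view $v_0$ has exactly $2t$ changed blocks, and they lie in the distinct cells $c_1,\dots,c_{2t}$. The realization shows that $c_2,\dots,c_{2t}\in\Gamma(c_1)$. By~\eqref{eq:class}, the class $\kappa=\chi(c_1)$ contains exactly one changed block, say block $i$. Hence
\[
K_{v_0,\kappa}(x)\oplus K_{v_0,\kappa}(x')=\col(X_i)\oplus\col(X_i')\ne0,
\]
which contradicts $v_0\in V$.
\end{proof}

\subsection{Recovering a string from its tag}

In this subsection, $x$ is an unknown $G_0$-rich string of length at most $n$. We are given $\Tag(x)$ and a string $y$ that has a $(t,b_1)$-alignment with $x$.

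A \emph{description} is a list of at most $t$ sites in $y$, with their replacements, that forms a $(t,b_1)$-alignment of $y$ with some string $\hat x$. The empty list describes $y$ itself. By the choice of $G$, both $y$ and $\hat x$ are admissible. A description \emph{passes} if $\Tag_v(\hat x)=\Tag_v(x)$ for every view $v$ that is good for it. Every description of $x$ passes.

\begin{lemma}[Finding candidates]\label{lem:candidates}
In time $O(n)$ one can list $O(\sqrt n)$ passing descriptions, one of which describes $x$.
\end{lemma}

\begin{proof}
First compute $\Tag(y)$. For every view, store the blocks, node lengths, and cells of $y$, together with the block that contains each position.

Next, for each shape $\sigma$ of size at most $t$, with view set $V$, list the elements of $\Lambda_\sigma\bigl((F_v(y)-F_v(x))_{v\in V}\bigr)$ that lie in $\F_p^m$, and read them as cells. By Corollary~\ref{cor:labels}, this gives $O(1)$ cells in time $O(p)$.

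Now enumerate all descriptions in which every site has position within $CD$ of $cD$ for some listed cell $c$. There are $O(D^t)=O(\sqrt n)$ of them, because $M\ge2t$. If $x=y$, then the empty description describes $x$. Otherwise, apply Lemma~\ref{lem:realize} to a reduced $(t,b_1)$-alignment of $y$ with $x$. The resulting realization has size at most $t$, so all its labels have been listed. By part (b) of that lemma, this alignment is among the enumerated descriptions.

Each description can be tested in time $O(\log n)$. The intact markers are determined by the $O(1)$ symbols around the sites. For an intact marker, at most $t$ blocks and $tM$ nodes are affected, and these determine which values of $r$ are good. In a good view, $\Tag_v(\hat x)$ is obtained from $\Tag_v(y)$ by replacing the terms of the changed blocks. We keep the descriptions that pass.
\end{proof}

\begin{theorem}[Recovery]\label{thm:recovery}
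Given $y$ and $\Tag(x)$, in time $O(n)$ one can compute
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item the string $x$, if $s_0=2t-1$;
\item a list of $O(1)$ strings that contains $x$, if $s_0=t$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), let $\hat x$ have a passing description. Its tag agrees with that of $x$ in all but an $\eta/2$ fraction of the views. Also $d_{b_1}(x,\hat x)\le2t$, so Lemma~\ref{lem:align}(a) gives a $(2t,\lambda)$-alignment of $x$ and $\hat x$. By Theorem~\ref{thm:separation}, $\hat x=x$. We may thus apply any description returned by Lemma~\ref{lem:candidates}.

For (b), let $v$ be good for a description of $\hat x$, and write $\hat X_i$ for the blocks of $\hat x$. The \emph{$v$-signature} of $\hat x$ is the set of pairs $(i,\col(\hat X_i))$ over the changed blocks. It depends only on $v$, $y$, and $\hat x$. Conversely, $v$, $y$, and the signature determine $\hat x$. Indeed, two strings that are each within $d_{b_1}$-distance $t$ of a block of $y$, and have the same color, are equal by Lemma~\ref{lem:color}.

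We claim that only $O(1)$ strings have passing descriptions. For each such $\hat x\ne y$, fix one passing description, and let $V$ be its set of good views. Reduce the description and apply Lemma~\ref{lem:realize} to $y$ and $\hat x$. This gives a realization of size at most $t$ with value $(F_v(y)-F_v(x))_{v\in V}$. In particular, realizations of the same shape have the same value. In each view $v\in V$, the signed set of points determines the $v$-signature, since addresses identify the blocks of $y$. It therefore determines $\hat x$.

Suppose that more than $JR\cdot3^{4tN}$ strings yield the same shape. Any collection of fewer than $N$ of their realizations has at most $4tN$ points in each view, and these points support at most $3^{4tN}$ signed sets. So at most $JR\cdot3^{4tN}$ of the strings fail to contribute a new point in some view. We can thus build a fresh sequence of length $N$ with a common value, contradicting Theorem~\ref{thm:generic}(b). There are finitely many shapes, so the claim follows.

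To produce the list, compute for each description returned by Lemma~\ref{lem:candidates} its first good view and its signature in that view. By the claim, only $O(1)$ distinct pairs occur. Keep one description for each pair, and write out the corresponding strings.
\end{proof}

\section{The codes}\label{sec:codes}

\subsection{Protecting the tag}

Write the tag as a string $z\in\Sigma^h$, where $h\log q$ exceeds its length in bits by $O(1)$. For large $n$ we have $h\le\gamma\log n$, so $\col(z)$ is defined. Following the usual scheme (see, for example,~\cite{LGF25}), let $A(z)$ consist of $z$ followed by the bits of $\col(z)$, each repeated $2\lambda$ times. Here we regard two fixed symbols of $\Sigma$ as bits. The length of $A(z)$ is $h'=h+O(\log\log n)$.

\begin{lemma}[Tag code]\label{lem:tagcode}
If $z,z'\in\Sigma^h$ and $d_{b_1}(A(z),A(z'))\le2t$, then $z=z'$.
\end{lemma}

\begin{proof}
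Let $L=2tb_1=\lambda/2$. By Lemma~\ref{lem:align}(a), all but $L$ symbols of $A(z)$ are matched with equal symbols of $A(z')$ at most $L$ positions away. Each repeated bit occupies $4L$ positions, and $2L$ of them are at least $L$ positions from both ends of that stretch. One of these is matched, and its partner lies in the same stretch of $A(z')$. Hence $\col(z)=\col(z')$. By Lemma~\ref{lem:align}(b), $d_\lambda(z,z')\le2t$, so Lemma~\ref{lem:color} gives $z=z'$.
\end{proof}

\subsection{Encoding and decoding}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:list}]
\emph{Precomputation.} The constants, the maps $T_v$, and the quantifier-free formulas of Corollary~\ref{cor:labels} are computed in time independent of $n$. The prime $p$, the color table, and the class map $\chi$ are computed in time $o(n)$.

\emph{Encoding.} Use Lemma~\ref{lem:rich} to map a message $u\in\Sigma^{n-h'-1}$ to a $G_0$-rich string $x$ of length $n-h'$, and output
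\[
\Enc(u)=x\,A(\Tag(x)).
\]
This takes time $O(n)$. By~\eqref{eq:taglength}, the redundancy is
\[
(h'+1)\log q\le\Bigl(s_0+\frac{3\eps}4\Bigr)\log n+O(\log\log n)\le(s_0+\eps)\log n .
\]

\emph{Decoding.} Let $Y$ satisfy $d_b(\Enc(u),Y)\le t$. Remove the first $n-h'$ symbols of $Y$. By Lemma~\ref{lem:align}(b), what remains has a $(t,b_1)$-alignment with $A(\Tag(x))$. Enumerate the $(\log n)^{O(1)}$ strings that have such an alignment with it, and find one of the form $A(z)$. By Lemma~\ref{lem:tagcode}, $z=\Tag(x)$.

Now let $y$ be $Y$ with its last $h'$ symbols removed. By Lemma~\ref{lem:align}(b) again, $y$ has a $(t,b_1)$-alignment with $x$. Theorem~\ref{thm:recovery} returns $x$ when $s_0=2t-1$, and a list of $O(1)$ strings containing $x$ when $s_0=t$. Inverting the map of Lemma~\ref{lem:rich}, and discarding strings outside its image, gives $u$ or a list that contains $u$. The total time is $O(n)$.

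The output depends only on $Y$. It therefore contains the message of every codeword within distance $t$ of $Y$, which proves that the code is uniquely decodable in the first case and list decodable in the second.
\end{proof}

\section{Discussion and open problems}\label{sec:discussion}

For a fixed number of errors, the GV coefficient can be beaten without any search over error patterns. All constants in the construction are computable. Letting $\eps$ tend to zero slowly enough therefore gives redundancy $(2t-1+o(1))\log n$ in time $n^{1+o(1)}$.

\paragraph{The optimal coefficient.}
For list decoding, Theorem~\ref{thm:list} comes arbitrarily close to the sphere-packing bound. For unique decoding, we do not close the gap to $t\log n$. For substitutions alone, Yekhanin~\cite{Yek26} obtains the coefficient $2t-2$ over every fixed alphabet when $t\ge2$. Our views agree on a cell only up to a bounded offset. Generic checks tolerate such offsets, and it is not clear how to make structured checks, such as power sums, do the same.

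\paragraph{Dependence on the number of errors.}
Our function $f$ comes from exhaustive search and quantifier elimination. Can redundancy $(2+\eps)t\log n$ be achieved deterministically in time polynomial in both $n$ and $t$? The natural first step is to replace Theorem~\ref{thm:generic} by an explicit system with a fast decoder.

\paragraph{Systematic codes.}
Our encoder alters the message to make it rich. The tag gives a linear-time document exchange protocol for $G_0$-rich strings. Extending it to all strings would require stable addresses in the presence of long periodic or marker-free regions.

\appendix

\section{Proofs of the elementary lemmas}\label{app:elementary}

\begin{proof}[Proof of Lemma~\ref{lem:align}]
For (a), start with the alignment of $x$ with itself that has no sites, and apply the edits one at a time. When an edit replaces a substring of the current string, merge that substring and all sites that overlap or touch it into one site. The number of sites grows by at most one. The sum $\sum|\alpha_i|$ grows by at most the number of symbols removed, and $\sum|\alpha_i'|$ grows by at most the number inserted. Both numbers are at most $L$.

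For (b), by symmetry it suffices to treat removal from the ends. Take the alignment from (a), and let $\bar x,\bar x'$ be the shortened strings. Let $i\ge0$ be the largest index such that $u_0\alpha_1\cdots u_{i-1}\alpha_i$ is a prefix of $\bar x$ and $u_0\alpha_1'\cdots u_{i-1}\alpha_i'$ is a prefix of $\bar x'$. For $i=0$ both prefixes are empty. Let $\beta$ and $\beta'$ be the rest of $\bar x$ and $\bar x'$. If $i=s$, then $\beta=\beta'$ and we are done.

Suppose $i<s$. The lengths of $\beta$ and $\beta'$ differ by $\bigl|\sum_{j>i}(|\alpha_j|-|\alpha_j'|)\bigr|\le kL$. By the maximality of $i$, one of them has length less than $|u_i|+kL$. The two strings share the prefix of $u_i$ of length $\min\{|\beta|,|\beta'|,|u_i|\}$. After this prefix is removed, one has length at most $kL$ and the other at most $2kL$. We take these remainders as the last site, which gives $i+1\le k$ sites in all.
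\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rich}]
Let $U$ be the concatenation of all markers, and let $L=|U|$. Put $g=L\lceil\gamma_0\log n\rceil$ for a large constant $\gamma_0$. Split the input into \emph{chunks} of length $g$ and a remainder of length less than $g$. Regard a chunk as a sequence of $g/L$ letters from $\Sigma^L$, and call it \emph{poor} if none of these letters is $U$. For $\gamma_0$ large enough, the number of poor chunks is
\[
(q^L-1)^{g/L}\le q^{\,g-L-1-\lceil\log_qn\rceil}.
\]
A poor chunk can therefore be written with $g-L-1-\lceil\log_qn\rceil$ symbols, by converting it from base $q^L-1$ to base $q$. The conversion and its inverse take $O(g)$ word operations.

For each poor chunk, form a \emph{record} of length exactly $g$. It consists of $U$, one symbol saying whether another record follows, the index of the chunk, and the converted chunk. The output consists of one symbol saying whether there is any record, then the records, then the other chunks in order, and finally the remainder.

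The output is one symbol longer than the input, and the input can be read back from it in linear time. Every substring of length $3g$ contains a whole record or a whole chunk that is not poor, and hence contains $U$. We take $G_0=3g$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:color}]
Let $L=\lfloor\frac12\log_qn\rfloor$ and $\lambda'=16t^2\lambda$. Consider the graph on strings of length at most $L$ in which distinct strings are adjacent if their $d_{\lambda'}$-distance is at most $2t$. It has $O(\sqrt n)$ vertices. Each vertex has $(\log n)^{O(1)}$ neighbors, which can be listed in time $(\log n)^{O(1)}$. Greedy coloring thus produces a table of $O(\log\log n)$-bit colors in time $o(n)$.

Split a string $u$ of length at most $\gamma\log n$ into $O(1)$ consecutive pieces of length $L$, where the last piece may be shorter. Let $\col(u)$ consist of $|u|$ and the table entries of the pieces, padded to a common length.

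Suppose that $\col(u)=\col(u')$ and $d_\lambda(u,u')\le2t$. Then $|u|=|u'|$. Two applications of Lemma~\ref{lem:align}(b) show that corresponding pieces are at $d_{\lambda'}$-distance at most $2t$. They have the same table entry, so they are equal. Hence $u=u'$.
\end{proof}

\end{document}
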